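\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lma}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\hf}{\hat f}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bw}{\mathbf{w}}
\def\ep{\varepsilon}
\def\vp{\varphi}
\def\la{\lambda}
\def\om{\omega}
\def\p{\partial}

\begin{document}
\title{One-sided conservation laws and Hilbert's nineteenth problem for non-minimizing extremals in two dimensions.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract :} {\it Morrey proved that minimizers of regular variational integrals $\int f(x,u,\nabla u)$ of quadratic growth in two variables are smooth. We decide the same question for arbitrary $W^{1,2}$ critical points. The answer is negative : there is a real analytic integrand $f(u,\nabla u)$, uniformly convex in the gradient, with a bounded discontinuous critical point. The answer becomes positive when the trace $\xi\cdot f_\xi-2f$ of the stress-energy tensor is $O(|\xi|^2(\log|\xi|)^{-\alpha})$ for some $\alpha>1$. This is sharp, since the counterexample satisfies the bound with $\alpha=1$. The principal part of the equation may be non-linear and no rotational symmetry is required. The proof uses a non-linear version of Rivi\`ere's gauge, which turns the equation into an inequality in divergence form.}

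\section{Introduction}

A minimizer of a variational integral can be compared with other maps, while a general critical point is known only through its equation. In two dimensions this difference is decisive. Let $D\subset\R^2$ be a disc, let $\M$ be the space of real $m\times2$ matrices, and write $z=(x,y)\in D\times\R^m$. We call a smooth Lagrangian $f(z,\xi)$ on $D\times\R^m\times\M$ {\it regular} if, for some $\la>0$ and all $j,k\ge0$,
\begin{equation}\label{reg}
f_{\xi\xi}\ge\la\,\mathrm{Id},\qquad |\p_z^j\p_\xi^kf(z,\xi)|\le C_{jk}\,(1+|\xi|)^{2-k}.
\end{equation}
For $j+k\le2$ these are the classical natural growth conditions. An {\it extremal} is a map $u\in W^{1,2}(D,\R^m)$ which solves, in the sense of distributions,
\begin{equation}\label{EL}
\dv f_\xi(x,u,\nabla u)=f_y(x,u,\nabla u).
\end{equation}
Hilbert's nineteenth problem asks whether the solutions of regular analytic variational problems are analytic. In the present setting C.B. Morrey proved that this holds for minimizers (see \cite{Mo}). For other extremals the difficulty is to obtain continuity, since the right-hand side of (\ref{EL}) is only in $L^1$. Continuity is classical when $f$ does not depend on $y$, when $m=1$ and $u$ is bounded, or when $\|u\|_\infty$ is small (see \cite{LaU}, \cite{Gi}). {\bf Is every extremal of a regular Lagrangian smooth ? Is this true at least for bounded extremals ?}

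Growth conditions alone cannot give the answer. J. Frehse found a bounded discontinuous solution of a non-variational system with quadratic growth \cite{Fr1}. He then found an unbounded critical point of an integral $\int a(x,u)|\nabla u|^2$ \cite{Fr2}; see \cite{BeF} for further examples. His coefficient depends on $x$ through $\log\log(1/|x|)$, so that the singularity is already present in the Lagrangian. The irregular solutions of \cite{MuS} and \cite{Sz} come from smooth integrands, but these are not convex in $\xi$.

On the positive side, F. H\'elein proved that weakly harmonic maps from surfaces are smooth \cite{Hel}. T. Rivi\`ere \cite{Ri} obtained continuity for the conformally invariant quadratic Lagrangians. He wrote their equations as $-\Delta u=\Omega\cdot\nabla u$ with $\Omega\in L^2$ antisymmetric. The antisymmetry allowed him to construct a {\it bounded} matrix field $A$, and a field $B$, with
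\begin{equation}\label{Riv}
\nabla A-A\Omega=\nabla^\perp B,\qquad\mbox{whence}\qquad\dv(A\nabla u+B\nabla^\perp u)=0.
\end{equation}
Here $\nabla^\perp=(-\p_2,\p_1)$. Later two-dimensional results, such as \cite{DLR}, \cite{DiF} and \cite{GuT}, concern systems with a linear principal part or conformally invariant energies. To our knowledge the two questions above have remained open. Our first result answers both in the negative. It involves the following bound on the trace of the stress-energy tensor :
\begin{equation}\label{trace}
|\xi\cdot f_\xi(z,\xi)-2f(z,\xi)|\le C\,\frac{|\xi|^2}{(\log|\xi|)^{\alpha}}\qquad\mbox{for }|\xi|\ge2.
\end{equation}

\begin{Th}\label{th1}
For $m=2$ there is a real analytic regular Lagrangian $f(y,\xi)$, independent of $x$ and satisfying (\ref{trace}) with $\alpha=1$, which has on some disc a discontinuous extremal with $|u|\equiv1$. For $m=1$ there is such a Lagrangian with an unbounded extremal.
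\end{Th}

The left-hand side of (\ref{trace}) measures the failure of the integral to be invariant under dilations of the plane. Our second result, whose proof takes most of the paper, shows that the exponent $\alpha=1$ is the exact threshold.

\begin{Th}\label{th2}
Let $m\ge1$ and let $f$ be a regular Lagrangian satisfying (\ref{trace}) for some $\alpha>1$. Then every extremal is smooth in $D$. It is real analytic if $f$ is.
\end{Th}

The extremal is not assumed to be bounded, stable, or critical for variations of the domain. The Lagrangian need not be quadratic, homogeneous, rotation invariant, or close to the Dirichlet integrand. A typical example is
\[
f=|\xi|^2+\sqrt{1+Q_1(z,\xi)^2+Q_2(z,\xi)^2},
\]
where $Q_1,Q_2$ are uniformly positive quadratic forms in $\xi$ whose coefficients are bounded with all their derivatives.

\medskip
\noindent{\bf One-sided conservation laws.}
\medskip

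We prove theorem~\ref{th2} by extending (\ref{Riv}). Let $x_0$ be any point. Since the right-hand side of (\ref{EL}) is in $L^1$, on each dyadic annulus around $x_0$ the map $u$ is close to a fundamental solution $v\log r+\phi(\theta)$ of a frozen equation, and the errors are summable over the annuli. The energy of these fundamental solutions defines a Finsler metric on $\R^m$. If this metric is Riemannian, parallel transport preserves it. This is the form that antisymmetry takes here, and it is what keeps a gauge $A$ bounded.

A general Finsler metric is preserved by no linear transport. We use instead a non-linear transport which does not increase the norm as one approaches $x_0$. It leads to an equation
\begin{equation}\label{gauge0}
a\nabla A+W(\,\cdot\,,A)=\Psi+\nabla^\perp B .
\end{equation}
Here $A$ is $\R^m$-valued, like one row of the matrix in (\ref{Riv}), the potential $W$ replaces $-A\Omega$, and $\Psi$ is a source at our disposal. The conservation law then becomes an inequality, which is enough for regularity.

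To state it, for $1<p<2$ we set $q=p/(p-1)$, $\gamma=2/p-1$ and
\begin{equation}\label{norm}
\|G\|_{x_0}=\sum_{k\in\Z}2^{-k\gamma}\,\|G\|_{L^p(D_{2^k}(x_0)\setminus D_{2^{k-1}}(x_0))},
\end{equation}
where $D_\rho(x_0)$ is the disc of center $x_0$ and radius $\rho$. This is a norm of Herz type \cite{Her}. A number $2^k$, $k\in\Z$, is called dyadic.

\begin{Th}\label{th3}
Let $f$ be as in theorem~\ref{th2}, let $\beta=(1+\alpha)/2$ and let $D'\Subset D$ be a disc. There exist $p\in[4/3,2)$, $\ep_0>0$ and $C$ with the following property. Let $u$ be an extremal, let $R<1$ be dyadic with $D_{8R}(x_1)\subset D'$, and assume that
\[
\ep^2:=\int_{D_{8R}(x_1)}(2+|\nabla u|^2)+\Big(\log\frac1R\Big)^{1-\beta}\le\ep_0^2 .
\]
Let $\Psi\in L^2(\R^2,\M)$ vanish outside $D_R(x_1)$, with $\|\Psi\|_{L^2}\le1$ and $\|\Psi\|_{x_0}\le\ep_0$ for all $x_0\in D_R(x_1)$. Then there exist $A,B\in W^{1,2}(D_R(x_1),\R^m)$ such that
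\begin{itemize}
\item[i)] $|A(x_0)|\le C(\|\Psi\|_{x_0}+\ep)$ for almost every $x_0\in D_R(x_1)$,
\item[ii)] $\|\nabla A\|_{L^2}\le C$ and $\|\nabla B\|_{L^p}\le C(\|\Psi\|_{L^p}+R^\gamma\ep)$,
\item[iii)] in the sense of distributions in $D_R(x_1)$,
\begin{equation}\label{law}
\dv\big(A\cdot f_\xi(x,u,\nabla u)+B\cdot\nabla^\perp u\big)\le\Psi\cdot\nabla u+C(1+|\nabla A|).
\end{equation}
\end{itemize}
\end{Th}

Besides the gauge equation of \cite{Ri}, the proofs borrow several ideas. Bounding a function at a point through polar coordinates centered there goes back to Wente \cite{We}. The good behavior of angular derivatives is central in \cite{LaR}, and differential equations for spherical means are used for linear equations in \cite{MaM}. The minimization problem of section~\ref{s-L} is analogous to the one which defines the self-energy of a dislocation \cite{GLP}. The linear estimates rest on Meyers' argument \cite{Me}. In theorem~\ref{th1} we keep Frehse's $\log\log$ profile, and we let $|\nabla u|$ play the role that $1/|x|$ has in \cite{Fr2}.

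The extremals of theorem~\ref{th1} have one singular point. We do not determine how large the singular set can be when (\ref{trace}) fails for all $\alpha>1$.

In section 2 we construct the potential $W$. Section 3 contains the proofs of theorems~\ref{th3} and~\ref{th2}, and section 4, which is independent of the rest, the proof of theorem~\ref{th1}. The estimates concerning the norm (\ref{norm}) are collected in the appendix.

\section{A substitute for the antisymmetric potential.}

In sections 2 and 3, $f$, $\beta$ and $D'$ are as in theorem~\ref{th3}, the variable $x$ stays in $D'$, and the constants depend only on $f$, $\alpha$ and $D'$ unless stated otherwise. For $n\in S^1$ we denote by $n^\perp$ its rotation by $\pi/2$. The mean over $n\in S^1$ is denoted by $\langle\,\cdot\,\rangle$. Homogeneous always means positively homogeneous.

\subsection{Homogeneous Lagrangians associated to $f$.}

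For $t\ge2$ define a function which is homogeneous of degree two in $\xi$ by
\[
\hf(t,z,\xi)=|\xi|^2e^{-2t}f\big(z,e^t\xi/|\xi|\big).
\]
By (\ref{reg}) all its derivatives are bounded for $1/2\le|\xi|\le2$. On the same set (\ref{trace}) gives $\hf_t=O(t^{-\alpha})$. We apply the interpolation inequality $\|h\|_{C^j}\le C\|h\|_{C^0}^{1-j/J}\|h\|_{C^J}^{j/J}$ to $h=\hf_t$ on balls of a fixed radius, with $J$ large. Since $\beta<\alpha$, every derivative of $\hf_t$ is $O(t^{-\beta})$ for $|\xi|=1$. Differentiating $f(z,\xi)=\hf(\log|\xi|,z,\xi)$ we find, at $t=\log|\xi|$,
\begin{equation}\label{ffh}
f_y=\hf_y,\qquad f_\xi=\hf_\xi+\hf_t\,\frac{\xi}{|\xi|^2},\qquad f_{\xi\xi}=\hf_{\xi\xi}+O(t^{-\beta}).
\end{equation}
Hence we can fix $T\ge2$ such that
\begin{equation}\label{T}
\hf_{\xi\xi}\ge\frac\la2\,\mathrm{Id}\quad\mbox{and}\quad|\hf_t|\le\frac\la4|\xi|^2\qquad\mbox{for }t\ge T,\ \xi\ne0.
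\end{equation}
From now on $w=(t,z)$ with $t\ge T$, and we use the distance
\[
d(w,w')=|t^{1-\beta}-t'^{\,1-\beta}|+|z-z'|.
\]

Consider a function of $w$, possibly of $n\in S^1$, and of one or two vector variables in each of which it is homogeneous. We call it {\it tame} if it is smooth where these vectors do not vanish and if, when they have length one, it is bounded with all its derivatives, those containing at least one $\p_t$ being $O(t^{-\beta})$. Thus $\hf$ and its derivatives are tame. A tame function whose degrees are at least one extends by zero to a function which is Lipschitz, for the distance $d$ in $w$, as long as the vector variables stay bounded. We also note that if $Q(w,\xi)$ is homogeneous of degree one in $\xi$, and is bounded and Lipschitz for $|\xi|=1$, then
\begin{equation}\label{lip}
|Q(w,\xi)-Q(w',\xi')|\le C|\xi-\xi'|+C|\xi'|\,d(w,w').
\end{equation}
Further Lipschitz parameters are treated like $w$. Set $\tau(\xi)=\max(T,\log|\xi|)$.

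\begin{Lma}\label{lm-scale}
Let $0<r\le e^{-2T}$, $t=\log(1/r)$ and $|\xi^0|\le1/r$. Then for all $\xi$ and $z$
\begin{gather}
|\xi^0|\,\big|\tau(\xi)^{1-\beta}-t^{1-\beta}\big|+|\xi^0|\,\tau(\xi^0)^{-\beta}\le C|\xi-\xi^0|+Cr^{-1}t^{-\beta},\label{sc1}\\
|f_\xi(z,\xi^0)-\hf_\xi(t,z,\xi^0)|\le Cr^{-1}t^{-\beta}.\label{sc2}
\end{gather}
\end{Lma}
{\bf Proof of lemma~\ref{lm-scale}.} The left-hand side of (\ref{sc1}) is at most $C|\xi^0|$. We may therefore assume $|\xi-\xi^0|\le|\xi^0|/2$ and $|\xi^0|\ge r^{-1/2}$. Then $|\tau(\xi)-\tau(\xi^0)|\le2|\xi-\xi^0|/|\xi^0|$, which reduces the claim to $\xi=\xi^0$. With $s=r|\xi^0|\le1$ we have $\tau(\xi^0)=t-\log(1/s)\ge t/2$, so the left-hand side is at most $Cr^{-1}t^{-\beta}s(1+\log(1/s))$. This proves (\ref{sc1}). If $|\xi^0|\ge e^T$, (\ref{sc2}) follows from (\ref{ffh}), (\ref{lip}) and (\ref{sc1}). Otherwise both terms in (\ref{sc2}) are bounded.\hfill$\Box$

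\subsection{The energy of fundamental solutions.}\label{s-L}

\begin{Lma}\label{lm-L}
There are tame $\R^m$-valued functions $P(w,v,n)$ and $b(w,v)$, of degree one in $v\in\R^m$, such that $X(w,v,n):=v\otimes n+P\otimes n^\perp$ satisfies
\begin{equation}\label{cell}
\langle P\rangle=0,\qquad\hf_\xi(w,X)\,n^\perp=b .
\end{equation}
The function $L(w,v):=\langle\hf(w,X)\rangle$ is tame of degree two, $L-\frac\la4|v|^2$ is convex in $v$, and
\begin{equation}\label{env}
L_v=\langle\hf_\xi(w,X)\,n\rangle,\qquad L_y=\langle\hf_y(w,X)\rangle .
\end{equation}
The map $v\mapsto L_v(w,v)$ is a bijection of $\R^m$ whose inverse is tame of degree one.
\end{Lma}
{\bf Proof of lemma~\ref{lm-L}.} Let $v\ne0$, so that $|v\otimes n+P\otimes n^\perp|\ge|v|>0$ for every $P$. By (\ref{T}), the differential of $P\mapsto\hf_\xi(w,v\otimes n+P\otimes n^\perp)n^\perp$ is symmetric, bounded and uniformly positive. This map is thus a diffeomorphism of $\R^m$. Call its inverse $\tilde P(w,v,n,b)$. The differential of $b\mapsto\langle\tilde P\rangle$ has the same three properties, so this second map has a unique zero $b(w,v)$. This gives the unique solution of (\ref{cell}), and uniqueness gives homogeneity.

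For $|v|=1$ both maps are uniformly bounded at the origin. Hence $b$ and $P$ are bounded. Implicit differentiation bounds all their derivatives, and every term of a derivative involving $\p_t$ contains a derivative of $\hf_t$. So $b$, $P$ and $L$ are tame.

When we differentiate $L$, the terms containing a derivative $\p P$ add up to $b\cdot\langle\p P\rangle=0$. This gives (\ref{env}). By (\ref{cell}) and the convexity of $\hf$,
\[
L(w,v)=\min\big\{\langle\hf(w,v\otimes n+P'(n)\otimes n^\perp)\rangle\ :\ P'\in L^2(S^1,\R^m),\ \langle P'\rangle=0\big\}.
\]
The quantity being minimized remains convex in $(v,P')$ after subtracting $\frac\la4|v|^2$. Hence $L-\frac\la4|v|^2$ is convex. The last assertion follows from this and the implicit function theorem.\hfill$\Box$

\medskip
We set $|v|_w=\sqrt{2L(w,v)}$. It is comparable to $|v|$, but need not be even in $v$.

\subsection{The transport and the potential.}

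\begin{Lma}\label{lm-V}
There is a tame $\R^m$-valued function $V(w,v,\vp)$, of degree one in $v\in\R^m$ and in $\vp\in\R^m$, such that
\begin{align}
L_y(w,\vp)\cdot v+L_v(w,\vp)\cdot V(w,v,\vp)&\ge0,\label{V1}\\
L_y(w,v)\cdot\vp+L_v(w,v)\cdot V(w,v,\vp)&\le0.\label{V2}
\end{align}
\end{Lma}
If $L$ is a Riemannian metric with Christoffel symbols $\Gamma$, the choice $V=-\Gamma(v,\vp)$ gives equality in both lines.

\medskip
\noindent{\bf Proof of lemma~\ref{lm-V}.} We omit $w$. By homogeneity it suffices to define $V$ when $|v|_w=|\vp|_w=1$. Let
\[
S=L_{vv}(v)^{-1}\big(L_y(v)-L_{vy}(v)v\big),\qquad (L_{vy}v)_i=\sum_j\p_{v_i}\p_{y_j}L\ v_j ,
\]
be the acceleration of the Finsler geodesic with velocity $v$ (see \cite{BCS}). Euler's relations $L_{vv}v=L_v$ and $v\cdot L_{vy}v=2L_y\cdot v$ give $L_v(v)\cdot S=-L_y(v)\cdot v$. Moreover $L_v(v)\cdot v=1$. With $\zeta=\vp-v$ and a constant $\Lambda>0$ we put
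\[
V=S-(L_y(v)\cdot\zeta)\,v+\Lambda\zeta .
\]
Since $L(v)=L(\vp)$, uniform convexity gives
\[
L_v(v)\cdot\zeta\le0,\qquad L_v(\vp)\cdot\zeta\ge\frac\la4|\zeta|^2 .
\]
The left-hand side of (\ref{V2}) equals $\Lambda L_v(v)\cdot\zeta$, so (\ref{V2}) holds. Next we have
\begin{align*}
L_y(\vp)\cdot v&=L_y(v)\cdot v+\zeta\cdot L_{vy}(v)v+O(|\zeta|^2),\\
L_v(\vp)\cdot S&=-L_y(v)\cdot v+\zeta\cdot\big(L_y(v)-L_{vy}(v)v\big)+O(|\zeta|^2),\\
-(L_y(v)\cdot\zeta)\,L_v(\vp)\cdot v&=-L_y(v)\cdot\zeta+O(|\zeta|^2).
\end{align*}
This is Taylor's formula if $|\zeta|\le|v|/2$, and it follows from the boundedness of all terms otherwise. Adding the three lines, we see that the left-hand side of (\ref{V1}) is at least $(\Lambda\la/4-C)|\zeta|^2$. We fix $\Lambda$ large.\hfill$\Box$

\begin{Lma}\label{lm-W}
There are a tame $\R^m$-valued function $k(w,v,n,\vp)$, of degree one in $v$ and in $\vp$, with $\langle k\rangle=0$, and an $\M$-valued function $W(w,\xi,n,\vp)$, homogeneous of degree one in $\xi$, such that
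\begin{gather}
W(w,\xi,n,\vp)\cdot\xi\ge\hf_y(w,\xi)\cdot\vp,\label{W1}\\
W(w,X,n,\vp)=-\hf_{\xi\xi}(w,X)\big(V(w,v,\vp)\otimes n\big)+k\otimes n\quad\mbox{for }X=X(w,v,n).\label{W2}
\end{gather}
Both sides of (\ref{W2}) are zero if $v=0$. For $|\vp|,|\vp'|\le1$ we have $|W|\le C|\xi|$ and
\begin{multline}\label{W3}
|W(w,\xi,n,\vp)-W(w',\xi',n',\vp')|\\
\le C|\xi-\xi'|+C|\xi'|\big(d(w,w')+|n-n'|+|\vp-\vp'|\big).
\end{multline}
\end{Lma}
{\bf Proof of lemma~\ref{lm-W}.} Define
\begin{gather*}
H(w,\xi,n,\vp)=\hf_y(w,\xi)\cdot\vp+\hf_\xi(w,\xi)n\cdot V(w,\xi n,\vp),\\
H_0(w,v,n,\vp)=H(w,X(w,v,n),n,\vp),\qquad k=\big(H_0-\langle H_0\rangle\big)\frac{v}{|v|^2}.
\end{gather*}
Since $Xn=v$, the functions $H_0$ and $k$ are tame. By (\ref{env}), $\langle H_0\rangle$ is the left-hand side of (\ref{V2}), so $\langle H_0\rangle\le0$. For $\xi\ne0$ we set
\[
W=-\hf_{\xi\xi}(w,\xi)(V\otimes n)+k\otimes n+(H-H_0)\frac{\xi}{|\xi|^2},
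\]
where $V$, $k$ and $H_0$ are evaluated at $v=\xi n$. For $\xi=0$ we set $W=0$. Using $\hf_{\xi\xi}\xi=\hf_\xi$ we get
\[
W\cdot\xi=-\hf_\xi n\cdot V+H-\langle H_0\rangle=\hf_y\cdot\vp-\langle H_0\rangle,
\]
which gives (\ref{W1}). If $\xi=X(w,v,n)$ then $H=H_0$, which gives (\ref{W2}). Finally $W$ is bounded and Lipschitz for $|\xi|=1$ and $|\vp|\le1$, so (\ref{W3}) is a case of (\ref{lip}).\hfill$\Box$

\section{Proof of theorems~\ref{th2} and~\ref{th3}.}

We place ourselves in the situation of theorem~\ref{th3}, and we decrease $\ep_0$ when needed. Put
\[
\mathcal O=D_{8R}(x_1),\quad U(x)=(x,u(x)),\quad\sigma=f_\xi(U,\nabla u),\quad g=\mathbf 1_{\mathcal O}\,f_y(U,\nabla u).
\]
Then $|\sigma|\le C|\nabla U|$, $|g|\le C|\nabla U|^2$ and $\|\nabla U\|_{L^2(\mathcal O)}\le\ep$. On $\mathcal O$ define
\[
\bw=(\tau(\nabla u),U),\qquad a=\hf_{\xi\xi}(\bw,\nabla u)+\frac{\hf_t(\bw,\nabla u)}{|\nabla u|^2}\,\mathrm{Id}.
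\]
We take $a=\mathrm{Id}$ where $\nabla u=0$ and outside $\mathcal O$. By (\ref{T}), $a(x)$ is a symmetric, bounded and uniformly positive operator on $\M$. Moreover
\begin{equation}\label{exact}
|\sigma-a\nabla u|+|g-\hf_y(\bw,\nabla u)|\le C\quad\mbox{in }\mathcal O,
\end{equation}
since by (\ref{ffh}) the left-hand side vanishes where $|\nabla u|\ge e^T$. We fix the exponent $p$ given by lemma~\ref{lm-A2} for ellipticity bounds valid both for $a$ and for $f_{\xi\xi}$.

The potential $W$ depends on a direction $n$. This should be the radial direction around $x_0$, but the equation for $A$ must not depend on $x_0$. We therefore set
\[
K(x)=\frac{x}{2\pi|x|^2},\qquad Y=K*|g|,\qquad\bn=\frac Y{|Y|},
\]
with $\bn=(1,0)$ where $Y=0$.

\subsection{The extremal seen from a point.}

Fix $x_0\in D_R(x_1)$ and write $x=x_0+r\nu$, $\nu=(\cos\theta,\sin\theta)$, $t=\log(1/r)$, for $0<r\le4R$. For $\ep_0$ small we have $4R\le e^{-2T}$. As in the appendix, for a $W^{1,2}$ map $\phi$ we denote by $\bar\phi(r)$ its mean on the annulus $D_r(x_0)\setminus D_{r/2}(x_0)$, and by $E_\phi(r)$ the $L^2$ norm of $\nabla\phi$ on this annulus. We write $\|G\|_{x_0,\rho}=\|\mathbf 1_{D_\rho(x_0)}G\|_{x_0}$. Let
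\[
w_0(r)=(t,\bar U(r))=(t,x_0,\bar u(r)),\qquad\om(r)=E_U(r)^2+t^{-\beta}.
\]
The curve $w_0$ has speed at most $C(E_U+t^{-\beta})/r$ for the distance $d$. Since $\beta>1$, lemma~\ref{lm-A4} i) and Fubini's theorem give
\begin{equation}\label{small}
\Big\|\frac{\om+E_U|U-\bar U|}r\Big\|_{x_0,4R}\le C\ep^2,\qquad\Big\|\frac{E_U+\om}r\Big\|_{L^2(D_{4R}(x_0))}\le C\ep .
\end{equation}

\begin{Lma}\label{lm-str}
There is a locally Lipschitz map $c:(0,4R]\to\R^m$ with
\begin{equation}\label{c}
|c|\le CE_U,\qquad r|c'|\le C\om,
\end{equation}
such that $\xi^0:=r^{-1}X(w_0(r),c(r),\nu)$ and
\[
\mathcal E:=|\nabla u-\xi^0|+|\xi^0|\big(d(\bw,w_0)+|\bn-\nu|\big)+\om/r
\]
satisfy $\|\mathcal E\|_{x_0,2R}\le C\ep$.
\end{Lma}
{\bf Proof of lemma~\ref{lm-str}.} With the cut-off function $\chi$ of lemma~\ref{lm-A3}, let
\[
F(r)=\frac1{2\pi}\int\chi\Big(\frac{|x'-x_0|}r\Big)g(x')\,dx',
\]
and let $M(r)\ge|F(r)|$ be the same integral with $|g|$ in place of $g$. Since $g=\dv\sigma$ in $\mathcal O$, an integration by parts gives $|F|\le CE_U$. Differentiating under the integral gives $r|F'|\le CE_U^2$. Let $Z$ be the matrix field with rows $K*g^i$, so that $\dv Z=g$. By lemma~\ref{lm-A3},
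\begin{equation}\label{ZY}
\|Z-r^{-1}F\otimes\nu\|_{x_0}+\|Y-r^{-1}M\nu\|_{x_0}\le C\ep^2 .
\end{equation}

We define $c(r)$ by $L_v(w_0(r),c(r))=F(r)$. Lemma~\ref{lm-L} and (\ref{lip}) give $|c|\le C|F|$ and (\ref{c}). In the same way
\begin{equation}\label{slow}
r\,\big|\p_r[Q(w_0(r),c(r),\nu)]\big|\le C\om\qquad\mbox{for each tame $Q$ of degree one.}
\end{equation}
Note also that $r|\xi^0|\le C\ep\le1$, so lemma~\ref{lm-scale} applies to $\xi^0$.

We have $\xi^0=r^{-1}(c\otimes\nu+P\otimes\nu^\perp)$ with $\langle P\rangle=0$. By (\ref{small}), (\ref{slow}) and lemma~\ref{lm-A4} iii), there is $u^0\in W^{1,2}(D_{4R}(x_0),\R^m)$ with
\begin{equation}\label{u0}
|\nabla u^0-\xi^0|\le C\om/r,\qquad\|\nabla u^0\|_{L^2}\le C\ep .
\end{equation}
Next let $s=\hf_\xi(w_0,X(w_0,c,\nu))\nu$. Its angular mean is $F$ by (\ref{env}), and (\ref{cell}) gives
\[
\hf_\xi(w_0,\xi^0)=r^{-1}F\otimes\nu+r^{-1}\big((s-F)\otimes\nu+b(w_0,c)\otimes\nu^\perp\big).
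\]
By (\ref{slow}) and lemma~\ref{lm-A4} iii), the last term is $\nabla^\perp\Theta+O(\om/r)$ for some $\Theta\in W^{1,2}$. Moreover (\ref{u0}), (\ref{sc2}) and (\ref{lip}) give
\[
|f_\xi(U,\nabla u^0)-\hf_\xi(w_0,\xi^0)|\le Cr^{-1}\big(\om+E_U|U-\bar U|\big).
\]
Hence, by (\ref{small}) and (\ref{ZY}), the field $G=Z-f_\xi(U,\nabla u^0)+\nabla^\perp\Theta$ satisfies $\|G\|_{x_0,4R}\le C\ep^2$. In $D_{4R}(x_0)$ equation (\ref{EL}) reads
\[
\dv\big(\tilde a\,\nabla(u-u^0)\big)=\dv G,\qquad\tilde a=\int_0^1f_{\xi\xi}\big(U,\nabla u^0+h\nabla(u-u^0)\big)\,dh .
\]
Lemma~\ref{lm-A2}, H\"older's inequality and (\ref{u0}) now yield $\|\nabla u-\xi^0\|_{x_0,2R}\le C\ep$.

For the other terms of $\mathcal E$, (\ref{sc1}) gives
\[
|\xi^0|\,d(\bw,w_0)\le C|\nabla u-\xi^0|+Cr^{-1}\big(t^{-\beta}+E_U|U-\bar U|\big).
\]
Since $|\xi^0|\le CM/r$, and since $\mu|\bn-\nu|\le2|Y-\mu\nu|$ for every $\mu\ge0$, we also have
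\[
|\xi^0|\,|\bn-\nu|\le C|Y-r^{-1}M\nu| .
\]
We conclude with (\ref{small}) and (\ref{ZY}).\hfill$\Box$

\subsection{Proof of theorem~\ref{th3}.}

{\it Step 1 : the truncated gauge equation.} Let $\mathrm{pr}$ be the nearest point projection of $\R^m$ onto its closed unit ball. For $A\in L^2(\mathcal O,\R^m)$ put
\[
\mathcal W[A]=\mathbf 1_{\mathcal O}\,W(\bw,\nabla u,\bn,\mathrm{pr}\,A),\qquad\mbox{so that}\quad|\mathcal W[A]|\le C\,\mathbf 1_{\mathcal O}|\nabla u|.
\]
Let $\tilde A$ be the solution of $\dv(a\nabla\tilde A)=\dv(\Psi-\mathcal W[A])$ on $\R^2$ given by lemma~\ref{lm-A2}, normalized to have mean zero on $\mathcal O$. The map $A\mapsto\tilde A$ is continuous on $L^2(\mathcal O)$ by dominated convergence, and its range is bounded in $W^{1,2}(\mathcal O)$. By Schauder's theorem it has a fixed point $A$. By the Poincar\'e lemma there is then a map $B$ such that
\begin{equation}\label{gauge}
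a\nabla A+\mathcal W[A]=\Psi+\nabla^\perp B\quad\mbox{in }\R^2 .
\end{equation}
Lemma~\ref{lm-A2} gives
\begin{equation}\label{AB}
\|\nabla A\|_{L^2}+\|\nabla B\|_{L^2}\le C,\qquad\|\nabla A\|_{L^p}+\|\nabla B\|_{L^p}\le C(\|\Psi\|_{L^p}+R^\gamma\ep).
\end{equation}
This proves ii).

\medskip
\noindent{\it Step 2 : a differential equation for the means of $A$.} Fix $x_0\in D_R(x_1)$ and set $\ep'=\|\Psi\|_{x_0}+\ep\le2\ep_0$. Since $\Psi$ vanishes outside $D_{2R}(x_0)$, we have $\|\Psi\|_{L^p}\le CR^\gamma\|\Psi\|_{x_0}$. By (\ref{AB}) and Poincar\'e's inequality,
\begin{equation}\label{init}
R^{-\gamma}\|\nabla A\|_{L^p}+|\bar A(R)|\le C\ep' .
\end{equation}
With $c$ from lemma~\ref{lm-str}, define
\[
\vp(r)=\mathrm{pr}\,\bar A(r),\qquad V_0(r)=V(w_0,c,\vp),\qquad k_0(r,\theta)=k(w_0,c,\nu,\vp).
\]
By (\ref{lip}), (\ref{c}) and $r|\vp'|\le CE_A$ we have
\begin{equation}\label{V0}
|V_0|+|k_0|\le CE_U,\qquad r|V_0'|+r|\p_rk_0|\le C(\om+E_UE_A).
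\end{equation}
Let $A^0(r)=\int_R^rV_0(s)\,ds/s$. Then $\nabla A^0=r^{-1}V_0\otimes\nu$ and $|\nabla A^0|\le C|c|/r\le C|\xi^0|$. In particular $\|\nabla A^0\|_{L^2(D_{2R}(x_0))}\le C\ep$. By (\ref{W3}) and (\ref{W2}),
\begin{gather*}
|\mathcal W[A]-W(w_0,\xi^0,\nu,\vp)|\le C\mathcal E+Cr^{-1}E_U|A-\bar A|,\\
W(w_0,\xi^0,\nu,\vp)=-\hf_{\xi\xi}(w_0,\xi^0)\nabla A^0+r^{-1}k_0\otimes\nu .
\end{gather*}
We apply (\ref{lip}) to $|\xi|\hf_{\xi\xi}+|\xi|^{-1}\hf_t\,\mathrm{Id}$ and use $|\hf_t(w_0,\xi^0)|\le Ct^{-\beta}|\xi^0|^2$. This gives, where $\xi^0\ne0$,
\[
|\xi^0|\,|a-\hf_{\xi\xi}(w_0,\xi^0)|\le C\mathcal E .
\]
Since $k_0$ has angular mean zero, (\ref{V0}) and lemma~\ref{lm-A4} iii) show that $r^{-1}k_0\otimes\nu$ differs from a field $\nabla^\perp\Theta'$, $\Theta'\in W^{1,2}$, by $O((\om+E_UE_A)/r)$. Altogether, in $D_{2R}(x_0)$,
\[
\mathcal W[A]=-a\nabla A^0+\nabla^\perp\Theta'+G,\qquad|G|\le C\mathcal E+Cr^{-1}E_U\big(E_A+|A-\bar A|\big).
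\]
Lemma~\ref{lm-str}, lemma~\ref{lm-A4} i) and (\ref{AB}) give $\|G\|_{x_0,2R}\le C\ep$. Equation (\ref{gauge}) implies
\[
\dv\big(a\nabla(A-A^0)\big)=\dv(\Psi-G)\quad\mbox{in }D_{2R}(x_0).
\]
By lemma~\ref{lm-A2} and (\ref{init}) we obtain $\|\nabla(A-A^0)\|_{x_0,R}\le C\ep'$.

We now apply lemma~\ref{lm-A4} ii) to the pair $(A,V_0)$, and also to the pair $(u,c)$, for which $|\p_ru-c/r|\le\mathcal E$. The derivatives $V_0'$ and $c'$ are controlled by (\ref{V0}) and (\ref{c}). We find that
\begin{equation}\label{ode}
\int_0^RJ(r)\,\frac{dr}r\le C\ep',\qquad\mbox{where}\quad J:=|r\bar A'-V_0|+|r\bar u'-c|+t^{-\beta}.
\end{equation}

\medskip
\noindent{\it Step 3 : the bound on $A$.} The function $N(r)=|\bar A(r)|_{w_0(r)}$ is locally Lipschitz. Suppose that $|\bar A|\le1$ on an interval $[r_1,R]$, so that $V_0=V(w_0,c,\bar A)$ there. At the points of this interval where $N>0$, inequality (\ref{V1}) gives
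\[
N\,rN'=-L_t(w_0,\bar A)+L_y(w_0,\bar A)\cdot r\bar u'+L_v(w_0,\bar A)\cdot r\bar A'\ge-CN\,J .
\]
Almost everywhere on $\{N=0\}$ we have $N'=0$. Hence $rN'\ge-CJ$ almost everywhere on $[r_1,R]$. Integrating, and using (\ref{init}) and (\ref{ode}), we get
\[
|\bar A(r_1)|\le C_1\ep',
\]
with $C_1$ independent of $r_1$ and $x_0$. We take $\ep_0$ so small that $|\bar A(R)|\le1/2$ and $2C_1\ep_0\le1/2$. By continuity of $\bar A$ the bound then holds for every $r_1\in(0,R]$. If $x_0$ is a Lebesgue point of $A$, letting $r_1\to0$ gives $|A(x_0)|\le C_1\ep'\le1/2$. This proves i), and shows that $\mathrm{pr}\,A=A$ almost everywhere in $D_R(x_1)$.

\medskip
\noindent{\it Step 4 : the conservation law.} By mollification, (\ref{EL}) may be tested with bounded $W^{1,2}$ maps of compact support. Hence $\dv(A\cdot\sigma)=\sigma\cdot\nabla A+g\cdot A$ in $D_R(x_1)$. We use (\ref{exact}), the symmetry of $a$, (\ref{W1}) and then (\ref{gauge}) :
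\begin{align*}
\dv(A\cdot\sigma)&\le\big(a\nabla A+\mathcal W[A]\big)\cdot\nabla u+C(1+|\nabla A|)\\
&=\Psi\cdot\nabla u+\nabla^\perp B\cdot\nabla u+C(1+|\nabla A|).
\end{align*}
Since $\nabla^\perp B\cdot\nabla u=-\dv(B\cdot\nabla^\perp u)$, this is (\ref{law}).\hfill$\Box$

\subsection{Proof of theorem~\ref{th2}.}

Let $x_1$ vary in a compact subset of $D'$. Then $\ep\to0$ as $R\to0$, uniformly in $x_1$. Set
\[
\Phi(\rho)=\rho^{-\gamma}\|\nabla u\|_{L^p(D_\rho(x_1))},
\]
and let $\delta\le1/4$ be dyadic. Given $\ep_1>0$, by duality there is $\Psi$, vanishing outside $D_{\delta R}(x_1)$, with
\[
(\delta R)^\gamma\|\Psi\|_{L^q}=\ep_1,\qquad-\int\Psi\cdot\nabla u=\ep_1\Phi(\delta R).
\]
H\"older's inequality gives $\|\Psi\|_{L^2}\le C\ep_1$ and $\|\Psi\|_{L^p}\le C\ep_1(\delta R)^\gamma$. Lemma~\ref{lm-A1}, with $\rho=\delta R$ and with $\rho=R/4$, gives
\[
\|\Psi\|_{x_0}\le C\ep_1\ \mbox{ for all }x_0,\qquad\|\Psi\|_{x_0}\le C\ep_1\delta^\gamma\ \mbox{ if }|x_0-x_1|\ge R/2 .
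\]
We can therefore fix $\ep_1$, independently of $\delta$ and $R$, such that theorem~\ref{th3} applies for all small dyadic $R$.

Adding a constant to $B$ does not affect (\ref{law}), so we assume that $B$ has mean zero on $D_R(x_1)$. Since $p\ge4/3$, Sobolev's inequality and ii) give
\[
\|B\|_{L^q(D_R(x_1))}\le CR^{1-2\gamma}\|\nabla B\|_{L^p}\le CR^{1-\gamma}(\ep_1\delta^\gamma+\ep).
\]
Take $\eta\in C^\infty_0(D_R(x_1))$ with $0\le\eta\le1$, $\eta=1$ on $D_{R/2}(x_1)$ and $|\nabla\eta|\le C/R$. By i), $|A|\le C(\ep_1\delta^\gamma+\ep)$ on the support of $\nabla\eta$. Testing (\ref{law}) with $\eta$ we obtain
\begin{align*}
\ep_1\Phi(\delta R)&\le\int\nabla\eta\cdot\big(A\cdot\sigma+B\cdot\nabla^\perp u\big)+C\int_{D_R(x_1)}(1+|\nabla A|)\\
&\le C(\ep_1\delta^\gamma+\ep)\,\Phi(R)+CR .
\end{align*}
We choose first $\delta$ and then $R_0$ so small that $\Phi(\delta R)\le\frac12\Phi(R)+CR$ for all dyadic $R\le R_0$. By iteration $\Phi(\rho)$ decays like a positive power of $\rho$, uniformly in $x_1$. Since $\gamma p=2-p$, Morrey's Dirichlet growth theorem shows that $u$ is locally H\"older continuous in $D'$, and hence in $D$.

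The remaining steps are classical (see \cite{Mo}, \cite{Gi}), and we recall them briefly. On discs where $u$ has small oscillation the Caccioppoli inequality holds. Gehring's lemma then gives $\nabla u\in L^s_{loc}$ for some $s>2$. A difference quotient $\phi$ of $u$, with increment $h$, solves a uniformly elliptic system $\dv(\tilde a\nabla\phi+G_1)=G_2$ with
\[
|G_1|\le C\mu(1+|\phi|),\qquad|G_2|\le C\mu|\nabla\phi|+C\mu^2(1+|\phi|),
\]
where $\mu=1+|\nabla u|+|\nabla u(\cdot+h)|$ is bounded in $L^s_{loc}$. For a cut-off function $\eta$ and any $\delta>0$ we have $\|\mu\eta\phi\|_{L^2}\le\delta\|\nabla(\eta\phi)\|_{L^2}+C\|\eta\phi\|_{L^2}$, with $C$ independent of $h$. Testing with $\eta^2\phi$ thus gives $u\in W^{2,2}_{loc}$. In the differentiated equation, $G_1$ is then locally in every $L^s$ with $s<\infty$, and $G_2$ in every $L^s$ with $s<2$. By Meyers' estimate $\nabla^2u$ is locally integrable to a power larger than $2$, so $\nabla u$ is H\"older continuous. Schauder theory gives smoothness. Smooth solutions of analytic elliptic systems are analytic \cite{Mo}.\hfill$\Box$

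\section{Discontinuous extremals.}

\subsection{Proof of theorem~\ref{th1} for $m=1$.}

For $\kappa\ge1$ let
\[
\ell(s)=\frac12\log(e^{2\kappa}+s^2),\qquad\phi(y,s)=\frac{s^2}2\exp\Big(\frac4\kappa\sin\big(y-\kappa\log\ell(s)\big)\Big),
\]
and $f(y,\xi)=\phi(y,|\xi|)$. This function is real analytic. Since $\ell\ge\kappa$, the derivatives of order $k\ge1$ of $\kappa\log\ell(|\xi|)$ are bounded by $C_k(1+|\xi|)^{-k}$, uniformly in $\kappa$. Hence
\[
\big|\p_y^j\p_\xi^k\big(f-\tfrac12|\xi|^2\big)\big|\le C_{jk}\,\kappa^{-1}(1+|\xi|)^{2-k},
\]
and $f$ is regular for every large $\kappa$. With
\[
\psi=y-\kappa\log\ell(s),\qquad\mu(s)=\frac{s\ell'(s)}{\ell(s)},\qquad Q=1-2\mu\cos\psi,
\]
we have $s\phi_s=2Q\phi$ and $\phi_y=\frac4\kappa\phi\cos\psi$. Since $0\le\mu\le1/\ell$, the first identity gives (\ref{trace}) with $\alpha=1$.

We look for a radial solution $\vartheta(r)$ with $s=-\vartheta'(r)>0$. In the variable $t=\log(1/r)$, equation (\ref{EL}) is
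\begin{equation}\label{rad}
\frac d{dt}(r\phi_s)=r^2\phi_y .
\end{equation}
We take as unknowns $\psi=\vartheta-\kappa\log\ell(s)$ and $v=trs$, and we denote $t\,d/dt$ by a dot. Then $s=e^tv/t$ and $\dot s/s=t-1+\dot v/v$. The relation $s=-\vartheta'$ means $\dot\vartheta=v$. Since $r\phi_s=t^{-1}vQ\exp(\frac4\kappa\sin\psi)$, this relation and (\ref{rad}) are equivalent, as long as $Q>0$, to
\begin{equation}\label{sys}
\dot\psi=v-\kappa\mu\Big(t-1+\frac{\dot v}v\Big),\qquad
\frac{\dot v}v-1+\frac4\kappa\,\dot\psi\cos\psi+\frac{\dot Q}Q=\frac{2v\cos\psi}{\kappa Q},
\end{equation}
where $\dot Q=2\mu\dot\psi\sin\psi-2s\mu'(s)(t-1+\dot v/v)\cos\psi$.

Let $(\psi,v)$ stay in a compact subset of $\R\times(0,\infty)$. As $t\to\infty$ we have, uniformly, $t\mu\to1$, $s\mu'=O(t^{-2})$ and $Q\to1$. The system (\ref{sys}) is linear in $(\dot\psi,\dot v)$. For large $t$ it can therefore be solved in the form $(\dot\psi,\dot v)=\mathcal F(t,\psi,v)$, where $\mathcal F$ is smooth and converges uniformly as $t\to\infty$ to
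\[
\mathcal F_\infty(\psi,v)=\Big(v-\kappa,\ v+v\Big(4-\frac{2v}\kappa\Big)\cos\psi\Big).
\]
This field vanishes at $(2\pi/3,\kappa)$. Its differential there is
\[
\begin{pmatrix}0&1\\-\sqrt3\,\kappa&1\end{pmatrix},
\]
and both eigenvalues have positive real part. A quadratic Lyapunov function thus provides a small closed elliptic region $\Sigma\subset\{v>0\}$ around this point, on whose boundary $\mathcal F_\infty$ points strictly outwards. The same is true of $\mathcal F(t,\cdot)$ for all $t\ge t_0$, if $t_0$ is large.

A solution which is in $\Sigma$ at a time $t_1>t_0$ therefore exists and lies in $\Sigma$ on $[t_0,t_1]$. So the initial values at $t_0$ whose solution stays in $\Sigma$ up to time $t_1$ form a non-empty compact set, which decreases with $t_1$. A point of the intersection of these sets gives a solution of (\ref{sys}) which stays in $\Sigma$ for all $t\ge t_0$.

The function $\vartheta=\psi+\kappa\log\ell(e^tv/t)$ solves (\ref{EL}) classically for $0<r<e^{-t_0}$. It satisfies
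\[
\vartheta=\kappa\log\log\frac1r+O(1),\qquad\int|\nabla\vartheta|^2=2\pi\int_{t_0}^\infty\frac{v^2}{t^2}\,dt<\infty .
\]
Along this solution $f_\xi\in L^2$ and $f_y\in L^1$. There are uniformly bounded cut-off functions which vanish near the origin, tend to $1$ elsewhere, and whose gradients tend to zero in $L^2$. Multiplying a test function by them shows that (\ref{EL}) holds across the origin. Thus $\vartheta$ is an unbounded extremal.

\subsection{Proof of theorem~\ref{th1} for $m=2$.}

We identify the target $\R^2$ with $\C$ and set
\begin{gather*}
s^2=\frac12\big(1+e^{2-2|y|^2}\big)|\xi|^2,\\
f(y,\xi)=\frac{s^2}2\exp\Big(\frac4\kappa\,\mathrm{Im}\Big[\frac{2y}{1+|y|^2}\,e^{-i\kappa\log\ell(s)}\Big]\Big).
\end{gather*}
This Lagrangian is real analytic. The factor $\frac12(1+e^{2-2|y|^2})$ is at least $1/2$. Both this factor and $2y/(1+|y|^2)$ are bounded with all their derivatives. As above, $f-s^2/2$ satisfies the derivative bounds of (\ref{reg}) with constants $O(1/\kappa)$, and $|\xi\cdot f_\xi-2f|\le Cs^2/\ell(s)$. So for large $\kappa$ the Lagrangian is regular and satisfies (\ref{trace}) with $\alpha=1$.

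For a map $\varrho\,e^{i\vartheta}$ we have
\[
s^2=\frac12\big(1+e^{2-2\varrho^2}\big)\big(\varrho^2|\nabla\vartheta|^2+|\nabla\varrho|^2\big).
\]
The functions $\frac12\varrho^2(1+e^{2-2\varrho^2})$ and $2\varrho/(1+\varrho^2)$ both have value $1$ and derivative $0$ at $\varrho=1$. Hence the Euler-Lagrange equation for $\varrho$ is satisfied by $\varrho\equiv1$, and the equation for $\vartheta$ is then that of $\phi(\vartheta,|\nabla\vartheta|)$. With the function $\vartheta$ constructed above, $u=e^{i\vartheta}$ is a $W^{1,2}$ map which solves (\ref{EL}) in the punctured disc. By the same cut-off argument it is an extremal in the whole disc. It takes every value of the unit circle in every punctured neighborhood of the origin.\hfill$\Box$

\appendix
\section{Appendix}

We keep the notations $(r,\theta)$, $\nu$, $\bar\phi$, $E_\phi$ and $\|\cdot\|_{x_0,\rho}$ of section 3.1. All discs are centered at $x_0$, the radius $\rho$ is dyadic, and $\mathcal R_r=D_r\setminus D_{r/2}$.

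\begin{Lma}\label{lm-A1}
For $1<p<2$ we have
\[
\int\frac{|G|}r\,dx\le C\|G\|_{x_0},\qquad\|G\|_{x_0}\le C\rho^\gamma\|G\|_{L^q(D_\rho)}+C\rho^{-\gamma}\|G\|_{L^p(\R^2\setminus D_\rho)}.
\]
\end{Lma}
{\bf Proof of lemma~\ref{lm-A1}.} Apply H\"older's inequality on each $\mathcal R_{2^k}$, using $2/q=1-\gamma$ and $2/p-2/q=2\gamma$, and sum over $k$.\hfill$\Box$

\begin{Lma}\label{lm-A2}
Let $a(x)$, $x\in\R^2$, be a measurable field of symmetric operators on $\M$ with $0<\la_1\le a\le\la_2$. There are $p\in[4/3,2)$ and $C$, depending only on $m,\la_1,\la_2$, such that the following holds.
\begin{itemize}
\item[i)] For $s\in[p,q]$ and $G\in L^s(\R^2,\M)$, the equation $\dv(a\nabla\phi)=\dv G$ has a solution with $\nabla\phi\in L^s(\R^2)$, unique up to constants. The linear operator $\mathcal S:G\mapsto\nabla\phi$ does not depend on $s$, and its norm on $L^s$ is at most $C$.
\item[ii)] If $\phi\in W^{1,p}(D_{2\rho})$ solves $\dv(a\nabla\phi)=\dv G$ in $D_{2\rho}$, then
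\[
\|\nabla\phi\|_{x_0,\rho}\le C\|G\|_{x_0,2\rho}+C\rho^{-\gamma}\|\nabla\phi\|_{L^p(D_{2\rho})}.
\]
\end{itemize}
\end{Lma}
{\bf Proof of lemma~\ref{lm-A2}.} Part i) is the argument of \cite{Me}. The projection $\Pi=\nabla\Delta^{-1}\dv$ is bounded on $L^s$ for $1<s<\infty$, and has norm one on $L^2$. By interpolation its norm tends to one as $s\to2$. The equation is equivalent to
\[
\nabla\phi=\Pi\big((\mathrm{Id}-a/\la_2)\nabla\phi+G/\la_2\big).
\]
Since $|\mathrm{Id}-a/\la_2|\le1-\la_1/\la_2$, it is uniquely solved by a Neumann series for all $s$ close to $2$.

For ii), assume first that $G=0$. By scaling we take $\rho=1$. Write $a\nabla\phi=\nabla^\perp\psi$ in $D_2$, and normalize $\phi$ and $\psi$ to have mean zero. If $\eta\in C^\infty_0(D_2)$ equals $1$ on $D_1$, then
\[
\dv\big(a\nabla(\eta\phi)\big)=\dv\big(a(\phi\otimes\nabla\eta)-\psi\otimes\nabla^\perp\eta\big)\quad\mbox{in }\R^2 .
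\]
Since $p\ge4/3$, $W^{1,p}(D_2)$ embeds in $L^q$. So i) gives $\|\nabla\phi\|_{L^q(D_1)}\le C\|\nabla\phi\|_{L^p(D_2)}$, and lemma~\ref{lm-A1} proves ii) in this case.

In general let $G_k=\mathbf 1_{\mathcal R_{2^k}}G$ for $2^k\le2\rho$. In $D_{2^{k-1}}$ the field $\mathcal SG_k$ is the gradient of a solution of the homogeneous equation. We use the case just treated on $D_{2^{k-2}}$, and lemma~\ref{lm-A1} outside this disc :
\[
\|\mathcal SG_k\|_{x_0}\le C2^{-k\gamma}\|\mathcal SG_k\|_{L^p}\le C2^{-k\gamma}\|G_k\|_{L^p}.
\]
Hence $H=\sum_k\mathcal SG_k$ satisfies $\|H\|_{x_0}+\rho^{-\gamma}\|H\|_{L^p}\le C\|G\|_{x_0,2\rho}$. It remains to apply the homogeneous case to the gradient field $\nabla\phi-H$.\hfill$\Box$

\begin{Lma}\label{lm-A3}
Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. For $h\in L^1(\R^2)$ set $h_\chi(r)=\frac1{2\pi}\int\chi(|x'-x_0|/r)\,h(x')\,dx'$. Then
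\[
\|K*h-r^{-1}h_\chi\,\nu\|_{x_0}\le C\|h\|_{L^1}.
\]
\end{Lma}
{\bf Proof of lemma~\ref{lm-A3}.} Take $x_0=0$. By Minkowski's inequality it suffices to bound, uniformly in $x'\ne0$, the norm of
\[
x\mapsto K(x-x')-\chi(|x'|/|x|)\,K(x).
\]
This function is bounded by $C/|x'|$ for $|x|\le|x'|/2$, and by $C|x'|/|x|^2$ for $|x|\ge2|x'|$. These two regions contribute geometric series with bounded sums. The remaining region meets a bounded number of dyadic annuli. There the function is at most $C/|x-x'|$, which gives a bounded contribution because $p<2$.\hfill$\Box$

\begin{Lma}\label{lm-A4}
Let $\phi,\psi\in W^{1,2}(D_\rho)$, and let $h(r)$ be locally Lipschitz on $(0,\rho]$.
\begin{itemize}
\item[i)] The function $\bar\phi$ is $C^1$, $r|\bar\phi'|\le CE_\phi$, and
\[
\big\|r^{-1}E_\psi\,(E_\phi+|\phi-\bar\phi|)\big\|_{x_0,\rho}\le C\|\nabla\psi\|_{L^2(D_\rho)}\|\nabla\phi\|_{L^2(D_\rho)}.
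\]
\item[ii)] We have
\[
\int_0^\rho|r\bar\phi'-h|\,\frac{dr}r\le C\|\p_r\phi-h/r\|_{x_0,\rho}+C\|h'\|_{x_0,\rho}.
\]
\item[iii)] Let $k(r,\theta)$ be locally Lipschitz with angular mean zero, and let $k^*(r)=\int_0^{2\pi}|\p_rk|\,d\theta$. Assume that $h$ and $k$ are bounded and that $h/r$, $k/r$ and $k^*$ are in $L^2(D_\rho)$. Then there is $\Theta\in W^{1,2}(D_\rho)$ with
\[
\big|\nabla\Theta-r^{-1}(h\otimes\nu+k\otimes\nu^\perp)\big|=\big|\nabla^\perp\Theta-r^{-1}(h\otimes\nu^\perp-k\otimes\nu)\big|\le k^* .
\]
\end{itemize}
\end{Lma}
{\bf Proof of lemma~\ref{lm-A4}.} Rescaling $\mathcal R_r$ to $\mathcal R_1$ and differentiating gives
\begin{equation}\label{mean}
r\bar\phi'(r)=\frac1{|\mathcal R_r|}\int_{\mathcal R_r}|x-x_0|\,\p_r\phi\ dx ,
\end{equation}
which proves the first two assertions of i). By Poincar\'e's inequality, the term of index $j$ of the norm in i) is at most $C$ times the product of the $L^2$ norms of $\nabla\psi$ and $\nabla\phi$ on $D_{2^j}\setminus D_{2^{j-2}}$. We sum over $j$ by the Cauchy-Schwarz inequality.

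By (\ref{mean}),
\[
|r\bar\phi'(r)-h(r)|\le\frac Cr\int_{\mathcal R_r}\Big|\p_r\phi-\frac{h(|x-x_0|)}{|x-x_0|}\Big|\,dx+\int_{r/2}^r|h'|\,ds .
\]
Fubini's theorem and the first inequality of lemma~\ref{lm-A1} give ii).

For iii) take $\Theta=\int_\rho^rh(s)\,ds/s+\int_0^\theta k(r,\theta')\,d\theta'$. It is single valued because $k$ has mean zero, and it satisfies the stated inequality in the punctured disc. It grows at most logarithmically and its gradient is in $L^2$. Hence it belongs to $W^{1,2}(D_\rho)$.\hfill$\Box$

\end{document}
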